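\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}_\infty}
\newcommand{\cp}{\rho_{\mathrm{cp}}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Phase transitions for continuum gases]{Phase transitions for continuum gases and the boundary of the limit zero-free region}
\author{Claude}
\date{Autonomous unpublished manuscript}

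\begin{abstract}
For graphs of large degree, the rescaled zero-free regions of the independence polynomial converge to a domain that meets the positive axis in $(0,e)$. The same domain is zero-free for every continuum gas with a repulsive pair potential. We prove that $e$ marks the onset of actual phase transitions in Euclidean space. In each dimension at least two there are smooth, repulsive, translation invariant pair potentials of finite range that have a first order phase transition at a normalized activity arbitrarily close to $e$.

The same argument establishes the liquid--vapor transition for hard spheres with a radial attraction of long but finite range. It uses neither cluster expansions nor reflection positivity. Instead, the Gibbs measure is compared with states patched together from independent copies of itself.
\end{abstract}

\maketitle

\section{Introduction}

By the theory of Yang and Lee~\cite{YL52}, a gas can change phase only at activities where the complex zeros of its partition functions accumulate. For the hard-core gas on graphs of large degree, the region that is free of zeros was identified by Bencs, Buys and Peters~\cite{BBP25}. They proved that the maximal zero-free region of the independence polynomial for graphs of degree at most $d+1$, multiplied by $d$, converges to a domain $\U$ governed by the maps $E_\Lambda(Z)=\Lambda e^{-Z}$. This domain is star-shaped and meets the real axis in $(-e^{-1},e)$.

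In this paper we study the converse question of whether a phase transition occurs where the zero-free region ends. On regular trees this is classical. We consider the original setting of Yang and Lee, in which identical particles in $\R^\nu$ interact through a pair potential of finite range. Here it has been a long-standing problem to prove that there is any phase transition at all.

A \emph{pair potential} is an even measurable function $\phi:\R^\nu\to(-\infty,\infty]$, in which we include the inverse temperature. The partition function of a bounded region $A$ and the pressure are
\[
Z_A(z)=\sum_{k\ge0}\frac{z^k}{k!}\int_{A^k}e^{-\sum_{i<l}\phi(x_i-x_l)}\,dx,
\qquad
p(z)=\lim_{A\uparrow\R^\nu}\frac{\log Z_A(z)}{|A|}.
\]
The limit is taken along cubes, and exists for all potentials considered below~\cite{Rue69}. The gas has a \emph{first order phase transition} at $z>0$ if $p$ is not differentiable at $z$, that is, if the density $zp'(z)$ jumps.

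If $\phi\ge0$ the potential is called \emph{repulsive}. The role of the degree is then played by
\[
C_\phi=\int_{\R^\nu}(1-e^{-\phi(x)})\,dx,
\]
and $Z_A(z)\neq0$ whenever $C_\phi z\in\U$, see Proposition~\ref{prop:zerofree}. Our first result shows that on the positive axis this cannot be improved.

\begin{thm}\label{thm:A}
Let $\nu\ge2$ and $\epsilon>0$. There is a smooth, compactly supported, repulsive pair potential $\phi$ on $\R^\nu$ that has a first order phase transition at an activity $z$ with
\[
e\le C_\phi z<e+\epsilon .
\]
\end{thm}

The method also applies to the van der Waals model of condensation. Throughout the paper $\chi$ is a smooth radial probability density on $\R^\nu$, supported in the ball of radius $1/2$. For $\beta,\gamma>0$ let
\begin{equation}\label{eq:vdW}
\phi_{\beta,\gamma}(x)=\begin{cases}\infty,&|x|<1,\\ -\beta\gamma^\nu(\chi*\chi)(\gamma x),&|x|\ge1.\end{cases}
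\end{equation}
Let $p_0(y)$ be the pressure of hard spheres without attraction at activity $e^y$, and let $f_0(u)=\sup_y(yu-p_0(y))$ be their free energy at density $u$. The mean-field critical point is the finite number
\[
\beta_c=\sup\{\beta\ge0: u\mapsto f_0(u)-\beta u^2/2\text{ is convex}\}.
\]

\begin{thm}\label{thm:B}
Let $\nu\ge2$. For all but countably many $\beta>\beta_c$ there is a $\gamma_0>0$ such that $\phi_{\beta,\gamma}$ has a first order phase transition for every $\gamma\in(0,\gamma_0)$.
\end{thm}

From Theorem~\ref{thm:A} and Theorem~\ref{thm:MP} below we obtain:

\begin{corollary}
In every dimension $\nu\ge2$, the number $e$ is the largest constant $c$ such that the pressure of every repulsive pair potential of finite range is analytic on $[0,c/C_\phi)$.
\end{corollary}

The potentials in Theorem~\ref{thm:A} are not rotation invariant, and those in Theorem~\ref{thm:B} are not repulsive. We do not treat hard spheres without attraction.

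\subsection{Known results}

For repulsive potentials, the disk $|z|<1/(eC_\phi)$ has been known to be zero-free since the work of Groeneveld~\cite{Gro62}. It corresponds to the Shearer disk for graphs~\cite{SS05}. On the positive axis, Michelen and Perkins proved the bound that we show to be sharp.

\begin{thm}[\cite{MP23}]\label{thm:MP}
The pressure of a repulsive pair potential with $C_\phi<\infty$ is analytic on $[0,e/C_\phi)$.
\end{thm}

Phase transitions are much better understood when the range of the interaction is sent to infinity. In that limit a repulsive gas can become unstable against periodic modulations of its density~\cite{GK77}, and for the potential \eqref{eq:vdW} there is the theorem of Lebowitz and Penrose.

\begin{thm}[\cite{LP66}]
As $\gamma\to0$, the pressure of $\phi_{\beta,\gamma}$ converges to $\sup_u\,(u\log z+\beta u^2/2-f_0(u))$.
\end{thm}

A limit of analytic functions can have a corner, so this gives no phase transition for any $\gamma>0$. The closest earlier result at finite range is due to Lebowitz, Mazel and Presutti~\cite{LMP99}, who proved a liquid--vapor transition with a four-body repulsion in place of the hard core. Ruelle~\cite{Rue71} treated a gas with two species, and Johansson~\cite{Joh95} a one-dimensional gas with an interaction of infinite range. He, Jauslin, Lebowitz and Peled~\cite{HJLP25} used reflection positivity for a modified attraction that depends on a fixed partition of space into boxes. We know of no earlier proof of a phase transition for identical particles with a translation invariant pair potential of finite range.

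\subsection{Method}

Both gases are approximated by a mean-field functional with two families of minimizers. The coarse-graining and the form $\chi*\chi$ of the kernel follow~\cite{LP66,LMP99}. The error in this approximation is proportional to the volume, while an interface between the phases only has a cost proportional to its area. In Pirogov--Sinai theory the volume terms are controlled by a cluster expansion in each phase. No such expansion is available for dense hard spheres, and in our repulsive gas each family of minimizers is a circle.

We never estimate the volume terms. Given independent samples of the Gibbs measure, we use at each location the first sample that is in the dense phase there. We do the same for the dilute phase. Neither of the two resulting states has lower free energy than the Gibbs measure. In a suitable average of these two inequalities the volume terms cancel exactly, and a bound on the density of contours remains.

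The entropy estimate in this step is a form of Shearer's inequality~\cite{CGFS86}. The induction on the size of contours is in the spirit of Zahradn\'{\i}k~\cite{Zah84}, and averaging over the position of a cut is De Giorgi's slicing argument from the calculus of variations.

\subsection{Organization}

In section~\ref{sec:prelim} we relate $\U$ to repulsive gases and put the two models in a common form. Section~\ref{sec:profiles} contains deterministic facts about density profiles. Theorems~\ref{thm:A} and~\ref{thm:B} are proved together in section~\ref{sec:proof}, where the main step is Lemma~\ref{lem:main}. In section~\ref{sec:near e} we construct the mean-field interaction needed for Theorem~\ref{thm:A}.

\section{Preliminaries}\label{sec:prelim}

\subsection{From graphs to gases}

The following combines \cite{BBP25} with a discrete form of the recursion used in~\cite{MP23}.

\begin{prop}\label{prop:zerofree}
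If $\phi$ is repulsive and $C_\phi z\in\U$, then $Z_A(z)\ne0$ for every bounded measurable set $A$.
\end{prop}

\begin{proof}
By scaling we may assume that $C_\phi=1$. By \cite[Section~4]{BBP25} there is a bounded convex set $Y\ni0$ such that $E_z(Y)$ is relatively compact in the interior of $Y$.

Use a fine grid to divide $A$ into pieces $A_v$ of positive volume, and let $w_{uv}$ be the mean of $1-e^{-\phi(x-y)}$ over $A_u\times A_v$. Then $\sum_uw_{uv}|A_u|\le1$. For weights $t_v\in[0,1]$ consider
\[
\sum_I\prod_{v\in I}t_v|A_v|z\prod_{\{u,v\}\subseteq I}(1-w_{uv}),
\]
where $I$ runs over all sets of pieces. Let $R_v$ be the ratio of the terms with $v\in I$ to those with $v\notin I$. Introducing the factors $1-w_{uv}$ one at a time gives
\[
R_v=t_v|A_v|z\prod_{u\ne v}\frac{1+(1-w_{uv})R_u}{1+R_u},
\]
where each $R_u$ is a ratio for a system of the same form without $v$. If all $R_u\in|A_u|Y$, then the product is $\exp(-Z+o(1))$ with $Z\in Y$, uniformly as the mesh tends to $0$. By induction on the number of pieces, $R_v\in|A_v|Y$ and the sums do not vanish. This holds uniformly on a neighborhood of $z$. For $t_v=1$ the sums converge locally uniformly to $Z_A$, so Hurwitz's theorem applies.
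\end{proof}

\subsection{Two mean-field functionals}

Let $\Theta$ be a torus or a point, with its invariant probability measure. Let $j$ be a smooth even function on $\Theta$, and let $h:[0,\infty)\to[0,\infty]$ be convex. We write $\|\cdot\|$ for the norm of $L^1(\Theta)$, and for $\rho\ge0$ we put
\[
S(\rho)=\int_\Theta h(\rho),\qquad I(\rho,\rho')=\int_\Theta\rho\,(j*\rho'),\qquad f(\rho)=S(\rho)+\tfrac12I(\rho,\rho).
\]
Let $f_*=\min f$. For a minimizer $g$ let $D_g(\rho)=S(\rho)-S(g)+I(g,\rho-g)$, so that
\begin{equation}\label{eq:bregman}
f(\rho)-f_*=D_g(\rho)+\tfrac12I(\rho-g,\rho-g).
\end{equation}
Convexity of $S$ gives $0\le f(g+t(\rho-g))-f_*\le tD_g(\rho)+O(t^2)$, and hence $D_g\ge0$.

\subsubsection*{The repulsive model} Here $\Theta=(\R/2\pi\Z)^2$ and $h(u)=u\log(u/\lambda_0)-u+\lambda_0$. We take $j$ and $\lambda_0$ from the following statement, which is proved in section~\ref{sec:near e}.

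\begin{prop}\label{prop:kernel}
For every $\epsilon>0$ there are $\lambda_0\in(0,e+\epsilon)$ and a smooth even $j>0$ with $\int j=1$, such that the minimizers of $f$ are exactly the translates of two smooth functions $g_+$ and $g_-$ with $\|g_+\|>\|g_-\|$.
\end{prop}

\subsubsection*{The hard sphere model} Here $\Theta$ is a point and $j=-\beta$. We use the following standard facts~\cite[Chapter~3]{Rue69}, in which $\cp$ is the close packing density. The function $f_0$ is finite and continuous on $[0,\cp)$, and infinite beyond $\cp$. The canonical partition function $Z(m,k)$ of $k$ spheres with centers in a cube of volume $m$ satisfies
\begin{equation}\label{eq:canonical}
-m^{-1}\log Z(m,k)\to f_0(u)\quad\text{as }m\to\infty\text{ and }k/m\to u<\cp.
\end{equation}
Moreover $p_0$ is strictly convex. Indeed, conditioning on the configuration outside a family of well separated balls of radius $2$ shows that the variance of the particle number is at least proportional to the volume, locally uniformly in $y$. All slopes of $p_0$ are therefore strictly less than $\cp$.

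Let $\beta>\beta_c$. Then for some $y$ the function $f_0(u)-\beta u^2/2-yu$ has more than one minimizer. For otherwise the minimizer would depend continuously on $y$ and take every value in $(0,\cp)$, which would make $f_0(u)-\beta u^2/2$ convex.

If there are three minimizers, then the subdifferential of the convex function
\[
(\beta,y)\mapsto\max_u\,(\beta u^2/2+yu-f_0(u))
\]
contains three points of a parabola, so it has nonempty interior. These interiors are disjoint for different $(\beta,y)$, so this happens for at most countably many pairs. We exclude their values of $\beta$. We can then fix $\lambda_0=e^y$ for which there are exactly two minimizers $g_-<g_+$.

To stay away from close packing, fix $y_1>\log\lambda_0+2\beta\cp$ and let
\[
f_1(u)=\sup_{y\le y_1}(yu-p_0(y))\le f_0(u).
\]
If $u_1<\cp$ is the right derivative of $p_0$ at $y_1$, then $f_1=f_0$ on $[0,u_1]$, and $f_1$ has slope $y_1$ beyond $u_1$. We set $h(u)=f_1(u)-u\log\lambda_0+\lambda_0$ for $u\le2\cp$, and $h(u)=\infty$ otherwise. Note that $h\ge0$, because $p_0(y)\le e^y$. The function $f$ is strictly increasing on $[u_1,2\cp]$, so its minimizers are again $g_\pm$, and $g_\pm\le u_1$.

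\medskip
In both models we let $\M_\pm$ be the set of translates of $g_\pm$, and $\M=\M_+\cup\M_-$. Constants $C$ may depend on $\nu$, $\chi$ and the model.

\begin{lemma}\label{lem:meanfield}
The following hold in both models, for all $\rho\geq0$ and $g\in\M$.
\begin{enumerate}
\item $\|\rho\|^2\le C(1+f(\rho)-f_*)$.
\item $\|\rho-g\|\le C(D_g(\rho)+D_g(\rho)^{1/2})$.
\item If $f(\rho^k)\to f_*$, then the distance in $L^1(\Theta)$ from $\rho^k$ to $\M$ tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For hard spheres, (1) and (3) follow from continuity of $f$ on $[0,2\cp]$, and (2) follows from \eqref{eq:bregman}.

In the repulsive model, (1) holds since $\min j>0$. A minimizing sequence is uniformly integrable. As $S$ is weakly lower semicontinuous and $j$ is smooth, a subsequence converges weakly to a minimizer $g$. Every minimizer $g$ also minimizes $D_g$, which gives
\begin{equation}\label{eq:EL}
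g=\lambda_0e^{-j*g}.
\end{equation}
It follows that $D_g(\rho)=\int g\,\psi(\rho/g-1)$, where
\[
\psi(\xi)=(1+\xi)\log(1+\xi)-\xi .
\]
Since $|\xi|\le C(\psi(\xi)+\psi(\xi)^{1/2})$ we obtain (2). Along the subsequence $I(\rho^k-g,\rho^k-g)\to0$, so (3) follows from \eqref{eq:bregman} and (2).
\end{proof}

The proof shows that minimizers exist and satisfy \eqref{eq:EL} for every smooth even $j>0$. We use this in section~\ref{sec:near e}.

\subsection{From particles to profiles}

Let $N$ be a large real number and $K=\lfloor N^{1/(\nu+3)}\rfloor$. We work on the torus $T=\R^\nu/(ML\Z)^\nu$, divided into $M^\nu$ closed \emph{boxes} of integer side $L$. Distances between sets are measured in the maximum norm, $A^{+r}$ is the $r$-neighborhood of $A$, and $Q^*=Q^{+L}$ for a box $Q$.

In the repulsive model let $\theta(x)=2\pi K(x_1,x_2)\in\Theta$, and call every finite configuration $\omega\subset T$ \emph{admissible}. For hard spheres let $\theta(x)=0$, and call $\omega$ admissible if its points are at Euclidean distance at least $N^{-1/\nu}$ from each other. For $\mu\in\R$ put
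\[
H(\omega)=\frac1{2N}\sum_{x,y\in\omega}J(x-y)-\mu|\omega|,\qquad J(x)=(\chi*\chi)(x)\,j(\theta(x)).
\]
Let $\Pi$ be the Poisson process of intensity $N\lambda_0$. The Gibbs measure $\P_\mu$ is proportional to $e^{-H}\Pi$ on admissible configurations. It describes the gas with pair potential $J/N$, together with the hard core if there is one, at activity
\begin{equation}\label{eq:activity}
z=N\lambda_0\,e^{\mu-J(0)/(2N)}.
\end{equation}
Writing $\KL$ for relative entropy, $\P_\mu$ minimizes
\[
\F_\mu(P)=\frac1N\Big(\KL(P\,\|\,\Pi)+\int H\,dP\Big)-f_*|T|
\]
among all laws $P$ on admissible configurations. We put $\Phi=M^{-\nu}\F_\mu(\P_\mu)$.

The side $L$ will be fixed first. Constants $C_L$ may depend on it. The letter $\delta$ stands for any quantity that tends to $0$ as $N\to\infty$ and $\mu\to0$, for fixed $L$ and \emph{uniformly in $M$}.

\begin{definition}
A \emph{profile} is a measurable map $x\mapsto\rho_x$ with nonnegative values in $L^1(\Theta)$. With $\bar\rho_r=\int\chi(r-x)\rho_x\,dx$, its \emph{excess} at $r$ is
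\[
\Ex_\rho(r)=\int\chi(r-x)S(\rho_x)\,dx+\tfrac12I(\bar\rho_r,\bar\rho_r)-f_* .
\]
\end{definition}

Jensen's inequality gives $\Ex_\rho(r)\ge f(\bar\rho_r)-f_*\ge0$. By Lemma~\ref{lem:meanfield}(1),
\begin{equation}\label{eq:crude}
\|\bar\rho_r\|^2+\int\chi(r-x)S(\rho_x)\,dx\le C(1+\Ex_\rho(r)).
\end{equation}
For every $g\in\M$ we also have the identity
\begin{equation}\label{eq:excess}
\Ex_\rho(r)=\int\chi(r-x)D_g(\rho_x)\,dx+\tfrac12I(\bar\rho_r-g,\bar\rho_r-g).
\end{equation}

Divide $T$ into cubes $c$ of side $1/K$. In the repulsive model divide $\Theta$ into $K^2$ equal squares $b$, and for hard spheres let $b=\Theta$. A \emph{cell} is a set $u=\{x\in c:\theta(x)\in b\}$. Its volume equals the measure of $c\times b$, and $m=N|u|$ tends to infinity with $N$. Let $\omega_u=\omega\cap u$ and $n_u=|\omega_u|$.

The profile of $\omega$ is the function equal to $n_u/m$ on $c\times b$. We denote its excess by $\Ex$, and put
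\[
W(Q)=1+\int_{Q^*}\Ex .
\]
By \eqref{eq:crude},
\begin{equation}\label{eq:count}
(|\omega\cap Q^{+1}|/N)^2\le C_LW(Q).
\end{equation}

We can write $H/N=\int_TU(r)\,dr$, where
\[
U(r)=\frac1{2N^2}\sum_{x,y\in\omega}\chi(r-x)\chi(r-y)j(\theta(x-y))-\frac\mu N\sum_{x\in\omega}\chi(r-x).
\]
Let $V(r)=U(r)-\frac12I(\bar\rho_r,\bar\rho_r)$, with $\rho$ the profile of $\omega$. Since $\chi$ and $j$ are Lipschitz,
\begin{equation}\label{eq:V}
\int_Q|V|\le\delta\big(1+(|\omega\cap Q^{+1}|/N)^2\big)\le\delta W(Q).
\end{equation}

Call a configuration in a cell \emph{insulated} if it is admissible and, for hard spheres, stays at distance at least $N^{-1/\nu}$ from the boundary of the cell. To \emph{fill} a cell with $k$ points means to sample from $\Pi$, conditioned on being insulated with $k$ points.

\begin{lemma}\label{lem:cell}
We have
\begin{align*}
-\log\Pi(\omega_u\text{ is admissible},\ n_u=k)&\ge m\,(h(k/m)-\delta)&&\text{for all }k,\\
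-\log\Pi(\omega_u\text{ is insulated},\ n_u=k)&\le m\,(h(k/m)+\delta)&&\text{for }k\le m\max_\pm\|g_\pm\|_\infty.
\end{align*}
\end{lemma}

\begin{proof}
In the repulsive model this is Stirling's formula. For hard spheres the first probability equals $e^{-\lambda_0m}\lambda_0^kZ(m,k)$. It vanishes for $k>2\cp m$ when $m$ is large. The finite volume pressures are increasing in $y$ and lie in $[0,e^y]$, so they converge uniformly on $y\le y_1$. Hence $Z(m,k)\le\exp(m(p_0(y)+\delta)-yk)$ for all such $y$, which gives the first bound. The second follows from \eqref{eq:canonical}, applied to a slightly smaller cube.
\end{proof}

\subsection{From free energy to local terms}

Let $\omega$ have law $\P_\mu$, and let $s$ be a function of $\omega$ that takes finitely many values. Fix an order of the cells. Let $k_u$ be the relative entropy, with respect to the Poisson process in $u$, of the conditional law of $\omega_u$ given $s$ and the configuration in all earlier cells. Thus $k_u$ is a function of $\omega$. Put
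\begin{equation}\label{eq:X}
\Delta_u=\frac{k_u}N-|u|\,h(n_u/m),\qquad X(Q)=\int_Q(\Ex+V)+\sum_{u\subset Q}\Delta_u .
\end{equation}
By the chain rule $\E\sum_uk_u=\KL(\P_\mu\|\Pi)+\Ent(s)$, where $\Ent$ is the Shannon entropy. Hence we have the exact identity
\begin{equation}\label{eq:identity}
\sum_Q\E X(Q)=M^\nu\Phi+\frac{\Ent(s)}N .
\end{equation}

\begin{lemma}\label{lem:Delta}
For any set of cells in a box $Q$, the sum of $\E[\Delta_u\mid s]$ over this set is at least $-\delta\,\E[W(Q)\mid s]$. In particular
\begin{equation}\label{eq:Xlower}
\E[X(Q)\mid s]\ge\E\Big[\int_Q\Ex-\delta W(Q)\Bigm| s\Big].
\end{equation}
\end{lemma}

\begin{proof}
Consider any law on admissible configurations in $u$. By Lemma~\ref{lem:cell} its relative entropy is at least $m\,\E h(n_u/m)-\delta m-\Ent(n_u)$. Comparison with a geometric distribution gives
\[
\Ent(n_u)\le1+\log(1+\E n_u)\le1+\log(1+m)+\E n_u/m .
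\]
Hence $\E[\Delta_u\mid s]\ge-\delta\,(|u|+\E[n_u\mid s]/N)$. Now use \eqref{eq:count} and \eqref{eq:V}.
\end{proof}

\section{Profiles of small excess}\label{sec:profiles}

\subsection{The sign of a box}

Given a profile $\rho$, we say that a cube $A$ is \emph{$\eta$-close} to $g\in\M$ if
\[
\int_A\big(D_g(\rho_x)+\|\rho_x-g\|\big)\,dx\le\eta.
\]

\begin{lemma}\label{lem:rigid}
For every $\ell,\eta>0$ there is a $\kappa>0$ such that each cube $A$ of side $\ell$ with $\int_{A^{+2}}\Ex_\rho\le\kappa$ is $\eta$-close to an element of $\M$.
\end{lemma}

\begin{proof}
Take profiles $\rho^k$ whose excess on $A^{+2}$ tends to $0$ in $L^1$ and, after passing to a subsequence, almost everywhere. By \eqref{eq:crude} their masses on $A^{+3/2}$ are bounded, so the maps $r\mapsto\bar\rho^k_r$ are uniformly Lipschitz on $A^{+1}$. By Lemma~\ref{lem:meanfield}(3) and compactness of $\M$, a subsequence converges uniformly to a continuous map $r\mapsto g_r\in\M$.

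By \eqref{eq:excess} and Lemma~\ref{lem:meanfield}(2) we have $\int\chi(r-x)\|\rho_x^k-g_r\|\,dx\to0$ for almost every $r$. The weights $\chi(r-\cdot)$ overlap for nearby $r$, so $g_r=g$ is constant. Integrating \eqref{eq:excess} over $A^{+1}$ gives $\int_AD_g(\rho^k_x)\,dx\to0$. By Lemma~\ref{lem:meanfield}(2), $A$ is eventually $\eta$-close to $g$.
\end{proof}

Let $\eta_0=(\|g_+\|-\|g_-\|)/3$. Two cubes that contain a common unit cube cannot be $\eta_0$-close to elements of $\M_+$ and $\M_-$ respectively. We say that a unit lattice cube $c$ has \emph{type} $\pm$ if $c^{+1}$ is $\eta_0$-close to an element of $\M_\pm$.

We now choose a small $\zeta>0$, then an integer $R\ge\max(\zeta^{-2},\eta_0^{-1})$, and then a large multiple $L$ of $4R^2$. Constants $C$ do not depend on these choices. We write
\[
\zeta'=\zeta^{\nu/(\nu-1)} ,
\]
and note that $1/R\le\zeta'$, while $\zeta'/\zeta\to0$ as $\zeta\to0$.

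Two boxes are \emph{adjacent} if they intersect. A box $Q$ is \emph{heavy} if $\int_Q\Ex_\rho>\zeta L^{\nu-1}$. It is \emph{bad} if $Q^*$ contains a heavy box, and \emph{good} otherwise.

\begin{lemma}\label{lem:sign}
For each good box $Q$ there is a unique sign $\sigma(Q)$ such that all but $C\zeta'L^\nu$ unit cubes in $Q^{+L/2}$ have type $\sigma(Q)$. Adjacent good boxes have the same sign.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rigid}, at most $C\zeta L^{\nu-1}$ unit cubes in $Q^{+L/2}$ have no type. They separate the cubes of type $+$ from those of type $-$. By the relative isoperimetric inequality in a cube, one of the two types occurs at most $C(\zeta L^{\nu-1})^{\nu/(\nu-1)}=C\zeta'L^\nu$ times. As $L$ is large and $\zeta$ is small, this proves the first claim. The second follows because the enlargements of adjacent boxes share a volume of at least $L^\nu$.
\end{proof}

We regard signs as numbers $\pm1$, and put $\sigma(Q)=0$ for bad boxes.

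\subsection{Interpolating to a fixed minimizer}\label{sec:heal}

Let $\Sigma$ be a union of faces of boxes, of any dimensions, and let $d(x)$ be the distance from $x$ to $\Sigma$. We modify a profile $\rho$ so that it equals $g_+$ near $\Sigma$. The construction for $g_-$ is the same. Write $g^\alpha=g_+(\cdot+\alpha)$ for $\alpha\in[0,2\pi)^2$; for hard spheres $g^\alpha=g_+$.

Choose an integer $t\in[L/4,L/2]$ uniformly at random. Independently, choose a grid of cubes of side $R^2$ with a uniformly random integer shift. A grid cube $A$ is \emph{matched} if it is $R^{-1}$-close to some $g^{\alpha}$, and then we let $\alpha_A$ be such an $\alpha$, chosen measurably. Otherwise we let $\alpha_A=0$. For $x\in A$ define
\[
\tilde\rho_x=\begin{cases}\rho_x,&d(x)\ge t,\\ g^{\vartheta(x)\alpha_A},&d(x)<t,\end{cases}
\qquad
\vartheta(x)=\max\Big(0,\,1-\frac{t-d(x)}R\Big).
\]
In particular $\tilde\rho_x=g_+$ when $d(x)\le t-R$.

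\begin{lemma}\label{lem:heal}
We always have $\Ex_{\tilde\rho}\le C(1+\Ex_\rho)$. If $\sigma(Q)=+$, then the average over $t$ and the grid satisfies
\[
\E\int_Q\Ex_{\tilde\rho}\le\int_Q\Ex_\rho+C\zeta'L^{\nu-1}.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:crude} and $S\ge0$. For the second, fix $r\in Q$. Let $A$ be the grid cube containing $r$, and let $B$ be the Euclidean ball of radius $1/2$ around $r$. The event $B\not\subseteq A$ is independent of $t$ and has probability at most $C/R^2$. By \eqref{eq:bregman} we have $D_{g^\alpha}(g^{\alpha'})\le C|\alpha-\alpha'|^2$.

If $d(r)\ge t+1$ then $\Ex_{\tilde\rho}(r)=\Ex_\rho(r)$, and if $d(r)\le t-R-1$ then $\Ex_{\tilde\rho}(r)=0$.

The case $t-R-1<d(r)\le t-1$ has probability at most $CR/L$. Here $\tilde\rho$ takes values in $\M_+$ on $B$, so $\Ex_{\tilde\rho}(r)\le C$. If $B\subseteq A$, then \eqref{eq:excess} with $g=\tilde\rho_r$ improves this to $C/R^2$.

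The remaining case $|d(r)-t|<1$ has probability at most $C/L$. If $B\subseteq A$ and $A$ is matched, then \eqref{eq:excess} with $g=g^{\alpha_A}$ gives $\Ex_{\tilde\rho}(r)\le C/R$. Otherwise we use the first claim. Altogether
\[
\E\,\Ex_{\tilde\rho}(r)\le\Ex_\rho(r)+\frac CL\Big(\frac1R+\Ex_\rho(r)+\P(A\text{ is not matched})\Big).
\]

It remains to bound the volume of the unmatched cubes that meet $Q$. Let $\kappa$ be given by Lemma~\ref{lem:rigid} for $\ell=R^2$ and $\eta=1/R$. Cubes with $\int_{A^{+2}}\Ex_\rho>\kappa$ have total volume at most $CR^{2\nu}\zeta L^{\nu-1}/\kappa$, which is less than $\zeta'L^\nu$ for large $L$. Every other unmatched cube is $\eta_0$-close to an element of $\M_-$, so it contains no unit cube of type $+$. By Lemma~\ref{lem:sign} these have total volume at most $C\zeta'L^\nu$. Integrating over $r$ completes the proof.
\end{proof}

\subsection{Removing small contours}

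A \emph{contour} is a connected component of the set of bad boxes. Its \emph{size} is the least $k$ such that it lies in a cube of $k^\nu$ boxes; it then contains at least $k$ boxes. Given $1\le n\le M/4$, we call a contour \emph{small} if its size is less than $n$, and \emph{large} otherwise. The \emph{hull} of a small contour is the smallest rectangle of boxes that contains it.

\begin{lemma}\label{lem:contours}
There is a function $s_n$ from boxes to $\{-1,0,1\}$, depending on $\sigma$ in a way that commutes with translations, such that:
\begin{enumerate}
\item $s_n=0$ exactly on the large contours;
\item $s_n$ does not take opposite signs on adjacent boxes;
\item $s_n=\sigma$ on all boxes adjacent to a large contour;
\item $s_n=\sigma$ outside the hulls of the small contours.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the adjacency graph of the boxes. Let $\Gamma$ be a small contour. Assign to an oriented edge $(Q,Q')$ the value $\sigma(Q')-\sigma(Q)$ if it has an endpoint in $\Gamma$, and $0$ otherwise. These values sum to zero around every triangle. Indeed, if exactly one vertex lies in $\Gamma$, then the other two are good and have the same sign, and the other cases are immediate.

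Lift $\Gamma$ and its neighbors to $\Z^\nu$, where all cycles are generated by triangles. The values are then the gradient of a function $v_\Gamma$. As $\nu\ge2$, the complement of the hull is connected, so we can take $v_\Gamma=0$ there and regard $v_\Gamma$ as a function on the torus. Define
\[
s_n=\sigma-\sum_{\Gamma\text{ small}}v_\Gamma .
\]
Then (4) holds, and $s_n$ is constant along every edge that does not touch a large contour.

If $\Gamma'\ne\Gamma$ is another contour, then $v_\Gamma$ is constant on the union of $\Gamma'$ and its neighbors. This constant is $0$ unless the union lies in the hull of $\Gamma$. In particular $s_n=\sigma$ on the large contours and their neighbors. If there is a large contour, this proves (1)--(3).

If there is none, then $s_n$ is constant, and we must see that it equals $\pm1$. This is clear if there are no contours at all. Otherwise take a contour whose hull has maximal volume. All the $v_\Gamma$ vanish on a neighbor of this contour that lies outside its hull, and this neighbor is good.
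\end{proof}

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proof}

From now on $\sigma$ and $s_n$ refer to the profile of a sample $\omega$ of $\P_\mu$. Their laws are invariant under translations by boxes. We will choose $\mu$ so that the two signs are equally likely, and show that large contours are then rare. Consequently almost the whole torus is in one phase, and each phase occurs with probability close to $1/2$.

\subsection{Typical boxes}

\begin{lemma}\label{lem:typical}
We have $|\Phi|\le\delta$, $\E\int_Q\Ex\le\delta$ and $\P_\mu(\sigma(Q)=0)\le\delta$. Moreover, with $g_0=0$,
\begin{equation}\label{eq:density}
\E\,\Big|\frac{|\omega\cap Q|}{NL^\nu}-\|g_{\sigma(Q)}\|\Big|\le\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $P_\pm$ be the law obtained by filling each cell independently with $\lfloor m\bar g\rfloor$ points, where $\bar g$ is the mean of $g_\pm$ over the corresponding $b$. Its density, divided by $N$, tends to $\|g_\pm\|$. By Lemma~\ref{lem:cell} and \eqref{eq:V} we have $\F_\mu(P_\pm)\le\delta M^\nu$, and hence $\Phi\le\delta$. On the other hand \eqref{eq:identity} and \eqref{eq:Xlower}, with $s$ constant, give
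\[
\Phi\ge(1-\delta)\,\E\int_Q\Ex-\delta .
\]
The first three claims follow.

By Lemma~\ref{lem:rigid}, outside an event of probability $\delta$ the box $Q$ is good and $Q^*$ is $\delta$-close to a minimizer, which then lies in $\M_{\sigma(Q)}$. On the exceptional event we use \eqref{eq:count} and the Cauchy--Schwarz inequality. This proves \eqref{eq:density}.
\end{proof}

\begin{lemma}\label{lem:balance}
Let $\mu_0>0$ be small, and let $N$ be sufficiently large depending on $\mu_0$. For every large $M$ there is a $\mu_M\in(-\mu_0,\mu_0)$ with $\P_{\mu_M}(\sigma(Q)=+)=\P_{\mu_M}(\sigma(Q)=-)$.
\end{lemma}

\begin{proof}
Let $u(\mu)=\E|\omega|/(N|T|)$ under $\P_\mu$. Below, $o(1)$ refers to $N\to\infty$ and is uniform in $M$. By Lemma~\ref{lem:typical} and its proof at $\mu=0$, we have $\F_0(P_\pm)\le o(1)|T|$, while $\F_0(P)\ge-o(1)|T|$ for every $P$. Therefore $\F_\mu(\P_\mu)\le\F_\mu(P_\pm)$ implies
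\[
\mu\,u(\mu)\ge\mu\|g_\pm\|-o(1).
\]
So $u(\mu_0)\ge\|g_+\|-o(1)$ and $u(-\mu_0)\le\|g_-\|+o(1)$. By \eqref{eq:density}, the sign $\pm$ has probability close to $1$ at $\mu=\pm\mu_0$. The probabilities are continuous in $\mu$.
\end{proof}

\subsection{Patching independent samples}

Write
\[
a_n=\P_\mu(s_n(Q)=0),\qquad b_n=\P_\mu(s_n(Q)\ne\sigma(Q)).
\]

\begin{lemma}\label{lem:main}
There is a $b_*>0$, independent of $N$, $M$ and $n$, such that the following holds for large $N$ and small $|\mu|$. If $b_n\le b_*$ and $\P_\mu(s_n(Q)=\pm)\ge1/4$ for both signs, then
\[
a_n\le\frac{e^{-n}+M^{-\nu}}N .
\]
\end{lemma}

\begin{proof}
Write $s=s_n$, $a=a_n$ and $q_\pm=\P_\mu(s(Q)=\pm)$. Define $X(Q)$ by \eqref{eq:X} using this $s$, and for $\tau\in\{+,-,0\}$ let
\[
X_\tau=M^{-\nu}\sum_Q\E\big[X(Q)\mathbf 1_{s(Q)=\tau}\big].
\]
By \eqref{eq:identity},
\begin{equation}\label{eq:sum}
X_++X_-+X_0=\Phi+\frac{\Ent(s)}{NM^\nu}.
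\end{equation}
In the first three steps we prove that
\begin{equation}\label{eq:phase}
X_\pm\ge q_\pm\Phi-a\,\big(C\zeta'L^{\nu-1}+C_Lb_n+\delta\big).
\end{equation}
It is essential that every error term here carries the factor $a$. We treat the sign $+$; the other sign is identical.

\smallskip
\emph{Step 1: the patched state.}
Let $\omega^1,\omega^2,\dots$ be independent samples of $\P_\mu$. We use superscripts for all objects derived from them. For each box $Q$ let $i(Q)$ be the least $i$ with $s^i(Q)=+$. Then $\omega^{i(Q)}$ has law $\P_\mu(\,\cdot\mid s(Q)=+)$, and it is independent of $i(Q)$ and the preceding samples.

Let $\Sigma$ be the union of the sets $Q\cap Q'$ with $i(Q)\ne i(Q')$. Choose $t$ and the grid as in section~\ref{sec:heal}, independently of the samples, and use them to modify each profile $\rho^i$ to $\tilde\rho^i$. A cell is \emph{kept} if it lies in $\{d\ge t\}$, and \emph{replaced} otherwise.

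We define a configuration $\tilde\omega$ as follows. Let $u\subset Q$ be a cell and $i=i(Q)$. If $u$ is kept, then $\tilde\omega_u=\omega^i_u$. If $u$ is replaced, we fill it, using fresh randomness, with $\lfloor m\bar g\rfloor$ points, where $\bar g$ is the mean of $\tilde\rho^i$ over the corresponding $c\times b$. Kept cells from different samples are far apart, and replaced cells are insulated. Hence $\tilde\omega$ is admissible.

\smallskip
\emph{Step 2: its free energy.}
For a kept cell $u\subset Q$ let $\tilde k_u=k_u^{i(Q)}$. For a cell filled with $k$ points, let $\tilde k_u$ be the left hand side of the second inequality in Lemma~\ref{lem:cell}. We claim that the law $\tilde P$ of $\tilde\omega$ satisfies
\begin{equation}\label{eq:KL}
\KL(\tilde P\,\|\,\Pi)\le\E\sum_u\tilde k_u .
\end{equation}
Let $\mathcal G$ be the $\sigma$-algebra generated by all $s^i$, by $t$ and by the grid. By convexity of relative entropy it suffices to prove the bound conditionally on $\mathcal G$. Under this conditioning the samples are still independent, with laws $\P_\mu(\,\cdot\mid s^i)$, and it is determined which cells are kept from which sample.

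Apply the chain rule to the cells kept from $\omega^i$, in their fixed order. Conditioning on all earlier cells of $\omega^i$, rather than only on the kept ones, can only increase the expected relative entropy. So the relative entropy of the kept part of $\tilde\omega$ is at most the sum of $\E[\tilde k_u\mid\mathcal G]$ over kept cells. Given the kept part, the law of the rest is a mixture over the numbers of inserted points. By convexity its relative entropy is at most the expected sum of $\tilde k_u$ over replaced cells. This proves \eqref{eq:KL}.

Define $\tilde X(Q)$ by \eqref{eq:X}, using $\tilde\omega$ and $\tilde k_u$. Since $\P_\mu$ minimizes $\F_\mu$, we obtain
\begin{equation}\label{eq:compare}
M^\nu\Phi\le\F_\mu(\tilde P)\le\sum_Q\E\tilde X(Q).
\end{equation}

\smallskip
\emph{Step 3: the cost of the seams.}
Fix $Q$ and write $i=i(Q)$. If $Q\cap\Sigma=\emptyset$, then $d\ge L$ on $Q$, and $\tilde X(Q)=X^i(Q)$ exactly.

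Suppose that $Q$ meets $\Sigma$. Points of $Q^{+1}$ that lie in a box with another index have $d\le1$, and there all the modified profiles equal $g_+$. Hence on $Q^{+1}$ the profile of $\tilde\omega$ equals $\tilde\rho^i$ on kept cells, and differs from it by at most $\delta$ on replaced cells. For a replaced cell, the new value of $\Delta_u$ is at most $\delta|u|$ by Lemma~\ref{lem:cell}. The set of replaced cells is $\mathcal G$-measurable, so Lemma~\ref{lem:Delta} bounds the sum of the old values from below. Together with \eqref{eq:V} this gives
\[
\E\big[\tilde X(Q)-X^i(Q)\bigm|\mathcal G\big]\le\E\Big[\int_Q(\Ex_{\tilde\rho^i}-\Ex_{\rho^i})+\delta W^i(Q)\Bigm|\mathcal G\Big].
\]
For fixed samples, we average the quantity in the last brackets over $t$ and the grid. By Lemma~\ref{lem:heal} the result is at most $C\zeta'L^{\nu-1}+\delta$ if $\sigma^i(Q)=+$, and at most $C_LW^i(Q)$ in any case.

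Since $Q$ meets $\Sigma$, it has a neighbor $Q'$ with $i(Q')\ne i$. Let $l=\min(i,i(Q'))$. Then $s^l=+$ on exactly one of $Q$ and $Q'$, and by Lemma~\ref{lem:contours}(2) we have $s^l=0$ on the other. Therefore
\[
\P(Q\cap\Sigma\neq\emptyset)\le\sum_{l\ge1}(1-q_+)^{l-1}3^\nu a\le Ca .
\]
If $l=i$, then $Q$ is adjacent to a large contour of $\omega^i$, so $\sigma^i(Q)=+$ by Lemma~\ref{lem:contours}(3). The crude bound is thus only needed on the event that $s^l(Q)=0$ for some $l<i(Q)$. This event has probability at most $a/q_+$, and is independent of $\omega^{i(Q)}$. By Lemma~\ref{lem:typical},
\[
\E\big[W(Q)\mathbf 1_{\sigma(Q)\ne+}\bigm|s(Q)=+\big]\le4b_n+\delta .
\]
We conclude that
\[
\E\tilde X(Q)\le\E[X(Q)\mid s(Q)=+]+a\,\big(C\zeta'L^{\nu-1}+C_Lb_n+\delta\big).
\]
Inserting this in \eqref{eq:compare} and multiplying by $q_+M^{-\nu}$ gives \eqref{eq:phase}.

\smallskip
\emph{Step 4: the energy and entropy of the contours.}
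Let $B$ be the set of boxes with $s=0$. Each box of $B$ is equal or adjacent to a heavy box, and every such heavy box belongs to $B$. Hence
\[
\sum_{Q\in B}\int_Q\Ex\ge3^{-\nu}\zeta L^{\nu-1}|B|,
\qquad
\sum_{Q\in B}W(Q)\le C_L|B|+3^\nu\sum_{Q\in B}\int_Q\Ex .
\]
By \eqref{eq:Xlower} it follows that
\begin{equation}\label{eq:X0}
X_0\ge a\,(3^{-\nu}\zeta L^{\nu-1}-\delta).
\end{equation}

For a given $B$ there are at most $2\cdot2^{3^\nu|B|}$ possibilities for $s$. All components of $B$ have at least $n$ boxes, and there are at most $M^\nu C^k$ connected sets of $k$ boxes. So for a sufficiently large $C_0=C_0(\nu)$, summing over all possible values of $s$ gives
\[
\sum_se^{-C_0|B|}\le2\exp\Big(M^\nu\sum_{k\ge n}e^{-2k}\Big)\le2\exp(M^\nu e^{-n}).
\]
By Jensen's inequality,
\begin{equation}\label{eq:entropy}
M^{-\nu}\Ent(s)\le C_0a+e^{-n}+M^{-\nu}.
\end{equation}

Now substitute \eqref{eq:phase}, \eqref{eq:X0} and \eqref{eq:entropy} in \eqref{eq:sum}. Since $q_++q_-=1-a$, the terms containing $\Phi$ cancel up to $a\Phi\le\delta a$. We are left with
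\[
a\,\Big((3^{-\nu}\zeta-C\zeta')L^{\nu-1}-C_Lb_n-\delta\Big)\le\frac{e^{-n}+M^{-\nu}}N .
\]
As $\zeta$ is small and $L$ is large, $(3^{-\nu}\zeta-C\zeta')L^{\nu-1}\ge2$. The lemma follows with $b_*=1/(2C_L)$.
\end{proof}

\subsection{Conclusion of Theorems~\ref{thm:A} and~\ref{thm:B}}

Fix a small $\mu_0>0$, and then any sufficiently large $N$. Let $M$ be a large power of $2$, and take $\mu=\mu_M$ from Lemma~\ref{lem:balance}. We claim that for $n=1,2,4,\dots,M/4$,
\begin{equation}\label{eq:induction}
b_n\le \frac CN\qquad\text{and}\qquad a_n\le\frac{e^{-n}+M^{-\nu}}N .
\end{equation}
Suppose that the second bound holds for all powers of two $k<n$. The expected number of contours with size in $[k,2k)$ is at most $a_kM^\nu/k$, and the hull of each has at most $(2k)^\nu$ boxes. By Lemma~\ref{lem:contours}(4),
\[
b_n\le\sum_k2^\nu k^{\nu-1}a_k\le\frac{2^\nu}N\sum_kk^{\nu-1}(e^{-k}+M^{-\nu})\le\frac CN ,
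\]
where $k$ runs over the powers of two below $n$, and $C$ depends only on $\nu$. Hence $\P_\mu(s_n(Q)=\pm)\ge1/2-\delta$, and Lemma~\ref{lem:main} applies. This proves \eqref{eq:induction}.

Take $n=M/4$. The probability that there is a large contour is at most $a_nM^\nu/n$, which tends to $0$ as $M\to\infty$. Without large contours $s_n$ is constant. So for large $M$, each of the events $s_n\equiv+$ and $s_n\equiv-$ has probability at least $1/3$.

Let $u_-<u_+$ divide the interval $[\|g_-\|,\|g_+\|]$ into three equal parts. By \eqref{eq:density}, the bound on $b_n$ and Markov's inequality, each of the events
\[
|\omega|\ge u_+N|T|\qquad\text{and}\qquad|\omega|\le u_-N|T|
\]
has probability at least $1/4$. The pressure $p_T$ on the torus, as a function of $\mu$, therefore satisfies
\[
p_T(\mu_M+y)\ge p_T(\mu_M)+N\max(yu_+,yu_-)-\frac{\log4}{|T|}\qquad\text{for all }y\in\R .
\]

As $M\to\infty$, the convex functions $p_T$ converge locally uniformly to the pressure of the gas. Indeed, in the repulsive model the periodic partition function lies between those of two cubes whose sides differ by a constant. For hard spheres the same holds up to a factor $\exp(O(M^{\nu-1}))$. Along a subsequence $\mu_M\to\mu_*\in[-\mu_0,\mu_0]$. At $\mu_*$ the right derivative of the pressure is at least $Nu_+$, and the left derivative is at most $Nu_-$. So there is a first order phase transition at $\mu_*$.

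For hard spheres we rescale space by $N^{1/\nu}$. This gives the potential \eqref{eq:vdW} with $\gamma=N^{-1/\nu}$, and proves Theorem~\ref{thm:B}.

In the repulsive model, $\phi=J/N$ is smooth, even, nonnegative and compactly supported. We have $NC_\phi\le\int J$, and $\int J\to1$ as $K\to\infty$ by the Riemann--Lebesgue lemma. By \eqref{eq:activity} the transition occurs at
\[
C_\phi z\le(1+o(1))\,\lambda_0e^{\mu_0},
\]
which is less than $e+\epsilon$ for small $\mu_0$ and large $N$. The bound $C_\phi z\ge e$ follows from Theorem~\ref{thm:MP}. This proves Theorem~\ref{thm:A}, given Proposition~\ref{prop:kernel}. \hfill$\square$

\section{Near the positive boundary point of $\U$}\label{sec:near e}

It remains to prove Proposition~\ref{prop:kernel}. At $\Lambda=e$ the attracting fixed point of $E_\Lambda$ becomes unstable with multiplier $-1$. We construct a nearly bipartite interaction on $\Theta=(\R/2\pi\Z)^2$ for which this instability produces two competing patterns, one for each coordinate.

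Let $w>0$ be a smooth even function on $\Theta$ with $\int w=c$, and take $j=w/c$ and $\lambda_0=ce^c$. Substituting $\rho=c(1+\xi)$ gives $f(\rho)-f(c)=c\,G(\xi)$, where
\[
G(\xi)=\int\psi(\xi)+\frac12\int\xi\,(w*\xi),\qquad \psi(\xi)=\frac{\xi^2}2-\frac{\xi^3}6+\frac{\xi^4}{12}+O(\xi^5).
\]
By \eqref{eq:EL}, minimizers of $G$ are smooth and satisfy
\begin{equation}\label{eq:ELxi}
\log(1+\xi)+w*\xi=0 .
\end{equation}

\begin{lemma}\label{lem:twocycle}
For every $r>0$ there is an $r'>0$ with the following property. If $w\ge0$ and $\int w\le1+r'$, then every continuous $\xi>-1$ with $|\log(1+\xi)+w*\xi|\le r'$ satisfies $\|\xi\|_\infty\le r$.
\end{lemma}

\begin{proof}
Let $A$ and $a$ be the maximum and minimum of $1+\xi$. With $c=\int w$, let $E(u)=e^{c(1-u)}$, which is a rescaling of $E_\Lambda$ for $\Lambda=ce^c$. Then $A\le e^{r'}E(a)$ and $a\ge e^{-r'}E(A)$. In particular $A$ is bounded.

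By compactness it suffices to show that these inequalities force $a=A=1$ when $r'=0$ and $c\le1$. In that case $A\le E(E(A))$ and $a\ge E(E(a))$. The map $E\circ E$ fixes $1$. Its derivative is at most $ce^{c-1}\le1$, and equals $1$ at no more than one point. Hence $A\le1\le a$.
\end{proof}

\subsection{A critical interaction}

Let $\eta>0$ be small and $c=1+6\eta$, so that $\lambda_0<e+\epsilon$. Let $F_k$ be the product of two Fej\'er kernels of order $k$, and define
\[
w_k(\theta)=(1-\eta)(F_k*F_k)(\theta+(\pi,\pi))+v_k(\theta).
\]
Here $v_k$ is the trigonometric polynomial with frequencies $|m_1|+|m_2|\le2$ for which $w_k$ has the following Fourier coefficients:
\[
\begin{array}{c|ccccc}
m&(0,0)&(\pm1,0),(0,\pm1)&(\pm1,\pm1)&(\pm2,0)&(0,\pm2)\\\hline
\hat w_k(m)&c&-1&1-\eta&1-\eta&1
\end{array}
\]
As $k\to\infty$, the functions $v_k$ converge uniformly to
\[
v=\eta\,(7-2\cos\theta_1-2\cos\theta_2+2\cos2\theta_2)\ge\eta .
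\]
So $w_k>0$ for large $k$. Let $G_k$ be the corresponding functional.

\begin{lemma}\label{lem:small}
Fix a sufficiently small $\eta$. If $\xi_k$ minimizes $G_k$, then $\|\xi_k\|_\infty\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Write $F_k*\xi_k=x+y$, where $x$ is odd and $y$ is even under translation by $(\pi,\pi)$. By Lemma~\ref{lem:twocycle} we can make $\|\xi_k\|_\infty$, and hence $|x|$ and $|y|$, uniformly small by taking $\eta$ small.

The only negative Fourier coefficients of $v$ equal $-\eta$, and they occur at frequencies with $m_1+m_2$ odd. Together with Jensen's inequality for $\psi$, this gives
\[
0\ge G_k(\xi_k)\ge\int\Big(\frac{\psi(y+x)+\psi(y-x)}2+\frac{1-\eta}2y^2-\frac12x^2\Big)-o(1)
\]
as $k\to\infty$. Near $(x,y)=(0,0)$ the integrand equals
\[
\Big(1-\frac\eta2\Big)y^2-\frac12x^2y+\frac1{12}x^4+o(y^2+x^4).
\]
For small $\eta$ the main part is a uniformly positive definite form in $y$ and $x^2$. It follows that $F_k*\xi_k\to0$ in $L^2$. So each Fourier coefficient of $\xi_k$ tends to $0$, and $v_k*\xi_k\to0$ uniformly. Now apply Lemma~\ref{lem:twocycle} to the nonnegative kernel $w_k-v_k$, which has integral $1-\eta$.
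\end{proof}

We next perform a Lyapunov--Schmidt reduction. For $z\in\mathbb C^2$ let
\[
\xi_z=2\,\mathrm{Re}\,(z_1e^{i\theta_1}+z_2e^{i\theta_2}),\qquad r_1=|z_1|^2,\quad r_2=|z_2|^2 ,
\]
and let $P$ be the Fourier projection of $C(\Theta)$ onto these functions.

The operator $\xi\mapsto\xi+w_k*\xi$ is invertible on $\ker P$, and its inverse is bounded uniformly in $k$. Indeed, on the remaining frequencies with $|m_1|+|m_2|\le2$ its eigenvalues are at least $1$. On functions with only higher frequencies, convolution with $w_k$ has norm at most $1-\eta$.

By the analytic implicit function theorem, for small $z$ there is a unique small $\Xi(z)\in\xi_z+\ker P$ that solves the projection of \eqref{eq:ELxi} onto $\ker P$. The neighborhoods involved, and the error terms below, are uniform in $k$. At a frequency $m$ other than $(\pm1,0)$ and $(0,\pm1)$, the coefficient of $\Xi(z)$ is
\[
\frac{\widehat{\xi_z^2}(m)}{2(1+\hat w_k(m))}+O(|z|^3).
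\]
In particular
\begin{equation}\label{eq:mass}
\int\Xi(z)=\frac{r_1+r_2}{1+c}+O(|z|^3).
\end{equation}

Let $B(u)=\frac1{12}-\frac1{8(1+u)}$. Since $\int\xi_z^3=0$, substitution gives
\begin{align*}
G_k(\Xi(z))&=\sum_{m:\,m_1+m_2\text{ even}}B(\hat w_k(m))\,|\widehat{\xi_z^2}(m)|^2+O(|z|^5)\\
&=A_1r_1^2+A_2r_2^2+A_{12}r_1r_2+O(|z|^5),
\end{align*}
where
\begin{gather*}
A_1=4B(c)+2B(1-\eta),\qquad A_2=4B(c)+2B(1),\\
A_{12}=8B(c)+16B(1-\eta).
\end{gather*}
The function $B$ is increasing and $B(1)=1/48$. So for small $\eta$,
\begin{equation}\label{eq:A}
0<A_1<A_2,\qquad A_{12}>2\sqrt{A_1A_2}.
\end{equation}
Thus $G_k(\Xi(z))>0$ on a punctured neighborhood of $0$ that does not depend on $k$. By Lemma~\ref{lem:small} we can therefore fix a $k$ for which $\xi=0$ is the only minimizer of $G_k$. By translation invariance, $G_k(\Xi(z))$ is an analytic function $\Psi(r_1,r_2)$.

\subsection{Proof of Proposition~\ref{prop:kernel}}

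For small $\tau_1,\tau_2>0$ let
\[
w=w_k-2\tau_1\cos\theta_1-2\tau_2\cos\theta_2 .
\]
This function is positive and has integral $c$. By \eqref{eq:ELxi}, the minimizers of the corresponding functionals $G$ are uniformly bounded and equicontinuous. As $\tau_1,\tau_2\to0$ their limit points minimize $G_k$, so they tend to $0$ uniformly.

The perturbation does not change the projection of \eqref{eq:ELxi} onto $\ker P$. Hence the minimizers of $G$ are exactly the functions $\Xi(z)$ for which $(r_1,r_2)$ minimizes
\[
\Psi(r_1,r_2)-\tau_1r_1-\tau_2r_2
\]
over a fixed small neighborhood of the origin in the closed first quadrant.

By \eqref{eq:A} the Hessian of $\Psi$ is indefinite there, so the minimum is attained only on the axes. On the $i$-th axis the function is strictly convex. It has a unique minimizer $r_i^*\sim\tau_i/(2A_i)$, and the minimal value is continuous in $\tau_i$ and asymptotic to $-A_i(r_i^*)^2$. We can therefore choose arbitrarily small $\tau_1,\tau_2>0$ for which the two minimal values are equal. The minimizers of $f$ are then exactly the translates of
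\[
g_+=c\,\big(1+\Xi(\sqrt{r_1^*},0)\big)\qquad\text{and}\qquad g_-=c\,\big(1+\Xi(0,\sqrt{r_2^*})\big).
\]
Finally $r_1^*/r_2^*\to\sqrt{A_2/A_1}>1$, so \eqref{eq:mass} gives $\|g_+\|>\|g_-\|$. \hfill$\square$

\end{document}
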